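\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=3cm,right=3cm,top=3cm,bottom=3cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\DeclareMathOperator{\interior}{int}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dev}{dev}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PR}{\mathrm{P}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\pp}{\mathsf{p}}
\newcommand{\dimH}{\dim_{\mathrm H}}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
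\newtheorem{lemma}[prop]{Lemma}
\newtheorem{fact}[prop]{Fact}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\numberwithin{equation}{section}

\title{The segments in the boundary of rank-one divisible convex sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the segments in the boundary of a $d$-dimensional non-symmetric irreducible divisible convex set fill a set of Hausdorff dimension less than $d-1$. This is optimal for every $d\geq4$: we construct examples where the dimension is arbitrarily close to $d-1$.
\end{abstract}

\maketitle

\section{Introduction}

Divisible convex sets are the universal covers of compact convex projective orbifolds. Their study goes back to Kuiper \cite{Kui} and Benz\'ecri \cite{Bz}, and an account of it can be found in \cite{Survey}. Throughout the paper $V=\R^{d+1}$ with $d\geq2$. An open set $\Omega\subset\PR(V)$ is \emph{properly convex} if it is a bounded convex subset of an affine chart, and $\Aut(\Omega)$ is its stabiliser in $\PGL(V)$. It is \emph{divisible} if a discrete subgroup of $\Aut(\Omega)$ acts cocompactly on it.

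\subsection{Rank-one divisible convex sets}\label{sec:rank}

One calls $\Omega$ \emph{reducible} if the cone over it is the sum of two convex cones lying in complementary proper subspaces, and \emph{irreducible} otherwise. By a theorem of Vey \cite[Th.\,3]{Vey}, if $\Omega$ is irreducible and divisible, then $\Aut(\Omega)$ acts irreducibly on $V$. One calls $\Omega$ \emph{symmetric} if $\Aut(\Omega)$ is semi-simple and acts transitively. The following notion comes from work of Islam \cite{Islam} and Zimmer \cite{Zimmer}; we use the formulation of \cite{Blayac}.

\begin{defi}
A point of $\partial\Omega$ is \emph{extremal} if it lies in no non-trivial open segment of $\partial\Omega$, and \emph{strongly extremal} if it lies in no non-trivial closed segment of $\partial\Omega$. A divisible convex set is \emph{rank-one} if it has a strongly extremal point.
\end{defi}

If $\Omega$ is reducible then, since $d\geq2$, the segment between any two extremal points lies in $\partial\Omega$. In particular rank-one divisible convex sets are irreducible. Zimmer's rank rigidity theorem gives a partial converse.

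\begin{fact}[{\cite[Th.\,1.4]{Zimmer}}]\label{fact:zimmer}
Let $\Omega$ be an irreducible divisible convex set. If $\Omega$ is not symmetric, or if the segment between some two extremal points meets $\Omega$, then $\Omega$ is rank-one.
\end{fact}

\subsection{The size of the union of the segments}

We denote by $\cN_\Omega$ the set of non-extremal points of $\partial\Omega$, and by $\cS_\Omega$ the union of all non-trivial closed segments of $\partial\Omega$. Thus $\cN_\Omega\subset\cS_\Omega$, and $\partial\Omega\smallsetminus\cS_\Omega$ is the set of strongly extremal points.

Answering a question of Benoist, Blayac \cite[Th.\,1.3]{Blayac} proved that the proximal limit set of a rank-one divisible convex set is all of $\partial\Omega$. That limit set is the closure of the set of extremal points (see \cite[\S1.2]{Blayac}), so his theorem says that $\cN_\Omega$ has empty interior in $\partial\Omega$. We prove that even $\cS_\Omega$ has smaller Hausdorff dimension than $\partial\Omega$.

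\begin{thm}\label{thm:gap}
Let $\Omega\subset\PR(\R^{d+1})$ be a rank-one divisible convex set. Then $\dimH\cS_\Omega<d-1$. More precisely, there is $\alpha>0$ such that $\cS_\Omega$ is a countable union of sets of upper box dimension at most $d-1-\alpha$.
\end{thm}

The non-$\mathcal C^1$ points of any convex hypersurface of $\R^d$ form a set of Hausdorff dimension at most $d-2$ \cite{AK}. Together with Fact~\ref{fact:zimmer}, this gives the following.

\begin{cor}
Let $\Omega\subset\PR(\R^{d+1})$ be a non-symmetric irreducible divisible convex set. Outside a set of Hausdorff dimension less than $d-1$, and in particular Lebesgue-almost everywhere, the points of $\partial\Omega$ are $\mathcal C^1$ and strongly extremal.
\end{cor}

The cases in which the boundary has been described suggest the stronger bound $\dimH\cS_\Omega\leq d-2$. For $d=2$ the set $\cS_\Omega$ is empty \cite{Bz}. For $d=3$, Benoist \cite[Th.\,1.1]{CD4} showed that it is the union of the boundaries of countably many triangles, and gave examples where it is non-empty. Islam--Zimmer \cite{IZ} and Bobb \cite{Bobb} obtained similar descriptions in higher dimension, with simplices in place of triangles, under additional assumptions. In the examples of Blayac--Viaggi \cite{BV}, which exist for all $d\geq3$, the set $\cS_\Omega$ is a countable union of boundaries of $(d-1)$-dimensional cones, and has dimension exactly $d-2$.

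Our second theorem shows that this stronger bound fails as soon as $d\geq4$, and that no bound depending only on $d$ improves on Theorem~\ref{thm:gap}.

\begin{thm}\label{thm:sharp}
For all $d\geq4$ and $\epsilon>0$, there exists a rank-one divisible convex set $\Omega\subset\PR(\R^{d+1})$ such that $\dimH\cN_\Omega>d-1-\epsilon$.
\end{thm}

Hence the supremum of $\dimH\cS_\Omega$ (or of $\dimH\cN_\Omega$) over rank-one divisible convex sets is $1$ for $d=3$, and is $d-1$, and not attained, for $d\geq4$. For $\epsilon\leq1$, the segments of the examples cannot be covered by countably many hyperplanes. We do not determine which values between $d-2$ and $d-1$ occur.

The proof of Theorem~\ref{thm:gap} does not use Blayac's theorem. It is a porosity argument, in the spirit of the theorem of Sullivan \cite{Sul84} and Tukia \cite{Tukia} on limit sets of geometrically finite Kleinian groups, with Hilbert balls in place of round balls. It starts from the same observation as the weak Shadow lemma \cite[Lem.\,3.1]{Blayac}. The strongly extremal points were known to have full Patterson--Sullivan measure \cite{BlayacPS}, but this gives no information on Lebesgue measure.

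The examples of Theorem~\ref{thm:sharp} rely on an idea of Blayac--Viaggi \cite{BV}: one bends \cite{JM} the double of a hyperbolic manifold with corners until each corner can be blown up to a totally geodesic cone. The arithmetic input is close to that of Gromov--Thurston \cite{GT} and Kapovich \cite{Kap}. We perform this operation along two orthogonal families of corners which cross each other (bending along orthogonal hypersurfaces also appears in \cite{BobbCusp}). At a crossing, the product of the two meridians has a double top eigenvalue. Inserting higher and higher powers of it in infinite words yields limits of rank two, and the images of these limits are the segments we are after. Segments in limit sets also occur, for non-cocompact groups, in work of Bobb--Farre \cite{BF}.

\subsection{Organisation of the paper}

Section~\ref{sec:reminders} collects elementary facts on the Hilbert metric. Section~\ref{sec:porosity} contains a porosity lemma (Lemma~\ref{lem:holes}), from which Theorem~\ref{thm:gap} is deduced in Section~\ref{sec:gap}.

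In Section~\ref{sec:polyhedron} we construct a hyperbolic polyhedron, and in Section~\ref{sec:examples} we build divisible convex sets out of it (Proposition~\ref{prop:examples}). In Section~\ref{sec:products} we estimate certain products in the dividing groups. Theorem~\ref{thm:sharp} is proved in Section~\ref{sec:sharp}.

\section{Reminders on the Hilbert metric}\label{sec:reminders}

Let $\Omega$ be a properly convex open set, seen in a Euclidean affine chart in which it is bounded. If $a,b\in\partial\Omega$ and $x,y\in\Omega$ are aligned in the order $a,x,y,b$, the \emph{Hilbert distance} is
\begin{equation}\label{eq:hilbert}
d_\Omega(x,y)=\frac12\log\frac{|b-x|\,|a-y|}{|a-x|\,|b-y|}.
\end{equation}
This is a proper $\Aut(\Omega)$-invariant metric for which segments are geodesics. We write $B_\Omega(x,R)$ for its open balls and $\vol$ for the Euclidean volume.

\begin{fact}\label{fact:hilbert}
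The following hold.
\begin{enumerate}
\item\label{it:homothety} Homotheties with centre in $\Omega$ and ratio in $(0,1]$ are $1$-Lipschitz for $d_\Omega$.
\item\label{it:concave} If $u:\Omega\to(0,\infty)$ is concave, then $\log u$ is $2$-Lipschitz for $d_\Omega$.
\item\label{it:doubling} For $0<r<R$ and $x\in\Omega$, we have $\vol B_\Omega(x,R)\leq\big(\frac{e^{2R}-1}{e^{2r}-1}\big)^d\vol B_\Omega(x,r)$.
\item\label{it:faces} If $x_n\to\xi$ and $y_n\to\eta$, with $\xi\neq\eta$ and $d_\Omega(x_n,y_n)$ bounded, then $\xi$ and $\eta$ lie in a common open segment of $\overline\Omega$.
\end{enumerate}
\end{fact}

\begin{proof}
Such a homothety maps $\Omega$ projectively onto a subset of itself, and the Hilbert metric decreases when the domain grows; this gives \eqref{it:homothety}. For \eqref{it:concave}, concavity gives $u(y)/u(x)\geq|b-y|/|b-x|\geq e^{-2d_\Omega(x,y)}$. If a line through $x$ leaves $\Omega$ at Euclidean distance $l$ forwards and $l'$ backwards, then it leaves $B_\Omega(x,R)$ at distance $ll'(e^{2R}-1)/(l'e^{2R}+l)$ forwards. Comparing with the same expression for $r$ gives \eqref{it:doubling}. For \eqref{it:faces}, pass to the limit in \eqref{eq:hilbert}: the limits of $a_n$ and $b_n$ must differ from $\xi$ and $\eta$.
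\end{proof}

We write $A\lesssim B$ or $A=O(B)$ for an inequality up to a multiplicative constant, and $A\asymp B$ when $A\lesssim B\lesssim A$. For box dimension and the mass distribution principle we refer to \cite{Fal}.

\section{A porosity lemma}\label{sec:porosity}

In this section and the next, $\Omega$ is a rank-one divisible convex set, and we take a point $o\in\Omega$ as the origin of the chart. For $\xi\in\partial\Omega$ and $t\geq0$ we set $\xi_t=(1-e^{-t})\xi$, and we call $\tau(\xi_t)=t$ the \emph{height} of this point. For $L\geq0$ we define $\psi_L$ on $\Omega\smallsetminus\{o\}$ by $\psi_L(\xi_t)=\xi_{t+L}$.

The function $e^{-\tau}$ is one minus the gauge of $\Omega$, so $\tau$ is $2$-Lipschitz by Fact~\ref{fact:hilbert}.\ref{it:concave}. By \eqref{eq:hilbert} we have $d_\Omega(\eta_t,\eta_{t'})\lesssim|t-t'|$, and therefore $d_\Omega(\xi_t,\eta_t)\lesssim d_\Omega(\xi_t,\eta_{t'})$ for all $t,t'$. Moreover $d_\Omega(\xi_t,\eta_t)$ is non-decreasing in $t$, by Fact~\ref{fact:hilbert}.\ref{it:homothety}. Hence there is a constant $A$ such that
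\begin{equation}\label{eq:rays}
d_\Omega(\xi_s,\eta_s)\leq A\,d_\Omega\big(\xi_t,[o,\eta)\big)\qquad\text{for all }\xi,\eta\in\partial\Omega\text{ and }s\leq t.
\end{equation}

For an integer $s\geq1$, let
\[K_s=\{\xi\in\partial\Omega:\text{ there is }\eta\in\partial\Omega\text{ with }[\xi,\eta]\subset\partial\Omega\text{ and }d_\Omega(\xi_s,\eta_s)\geq1\}.\]
Then $\cS_\Omega=\bigcup_sK_s$. Indeed, if $\xi\in\cS_\Omega$ and $\eta\neq\xi$ is an endpoint of a maximal segment of $\partial\Omega$ containing $\xi$, then $d_\Omega(\xi_s,\eta_s)$ is unbounded by Fact~\ref{fact:hilbert}.\ref{it:faces}. Let $\widehat K_s$ be the union of the rays $[o,\xi)$ with $\xi\in K_s$.

The next lemma provides, near each point of $\widehat K_s$, a ball of definite size which is pushed away from $\widehat K_s$ in a definite time. It is important that the constants do not depend on $s$.

\begin{lemma}\label{lem:holes}
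There are $R,L\geq1$ with the following property. For every $s\geq1$ and every $x\in\widehat K_s$ with $\tau(x)\geq s+2R$, there is $y\in\Omega$ with $d_\Omega(x,y)\leq R-1$ such that all points of $\psi_L(B_\Omega(y,1/L))$ are at distance at least $R$ from $\widehat K_s$.
\end{lemma}

\begin{proof}
Since $\Aut(\Omega)$ is irreducible, there are two distinct strongly extremal points $p_1,p_2$. For every $\omega\in\overline\Omega$, one of the segments $[\omega,p_1]$, $[\omega,p_2]$ meets $\Omega$. By compactness of $\overline\Omega$, there is $R_0$ such that one of them always meets $B_\Omega(o,R_0)$. We also take $R_0$ so large that the $\Aut(\Omega)$-translates of this ball cover $\Omega$, and we set $R=2R_0+1$.

Given $x$, choose $\gamma\in\Aut(\Omega)$ with $\gamma x\in B_\Omega(o,R_0)$. Then choose $p\in\{p_1,p_2\}$ and $y$ such that $\gamma y\in[\gamma o,p]\cap B_\Omega(o,R_0)$. We have $d_\Omega(x,y)\leq R-1$, and we claim that some $L$ works for all these choices.

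Suppose not. For each integer $n\geq1$ we then have data $s_n,x_n,\gamma_n,y_n$ as above, with the same $p$ after extraction, together with $v_n\in B_\Omega(y_n,1/n)$ and $\xi^n\in K_{s_n}$ such that $d_\Omega(\psi_nv_n,[o,\xi^n))<R$. Let $\eta^n$ be associated to $\xi^n$ by the definition of $K_{s_n}$. We have $\tau(v_n)\geq\tau(x_n)-2R\geq s_n$. Let $w_n$ be the point of $[o,\xi^n)$ with the same height as $v_n$. By \eqref{eq:rays},
\[d_\Omega(v_n,w_n)\leq AR\qquad\text{and}\qquad d_\Omega(\psi_nv_n,\psi_nw_n)\leq AR.\]
After extraction, the images under $\gamma_n$ of $o,\xi^n,\eta^n$ converge to points $\omega,\xi,\eta\in\overline\Omega$, and those of $v_n,w_n$ converge to points $v,w\in\Omega$.

The point $v$ is also the limit of $\gamma_ny_n$, so it lies on $[\omega,p]$. It differs from $\omega$ because $d_\Omega(o,v_n)\geq1/2$. The point $\gamma_n\psi_nv_n$ lies on the ray from $\gamma_no$ through $\gamma_nv_n$, beyond $\gamma_nv_n$ and at distance at least $n/2$ from it. It therefore converges to $p$. Since $p$ is extremal, Fact~\ref{fact:hilbert}.\ref{it:faces} shows that $\gamma_n\psi_nw_n$ converges to $p$ too. Hence $p\in[w,\xi]$, which forces $\xi=p$. As $[\xi,\eta]\subset\partial\Omega$ and $p$ is strongly extremal, we get $\eta=p$.

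The segments $\gamma_n[o,\eta^n]$ thus converge to $[\omega,\xi]$, which contains $w$. So $d_\Omega(w_n,[o,\eta^n))$ tends to $0$. By \eqref{eq:rays}, so does $d_\Omega(\xi^n_{s_n},\eta^n_{s_n})$, contradicting the choice of $\eta^n$.
\end{proof}

\section{Proof of Theorem~\ref{thm:gap}}\label{sec:gap}

Let $\sigma$ be the measure on $\partial\Omega$ such that, in the coordinates $(\xi,t)\mapsto\xi_t$,
\[\mathrm d\vol=(1-e^{-t})^{d-1}e^{-t}\,\mathrm dt\,\mathrm d\sigma(\xi).\]
It is comparable to the $(d-1)$-dimensional Hausdorff measure. Take $R$ and $L$ from Lemma~\ref{lem:holes} and fix $s$. Let $N$ be the open $R$-neighbourhood of $\widehat K_s$ for $d_\Omega$. It is star-shaped about $o$ by Fact~\ref{fact:hilbert}.\ref{it:homothety}. So the sets $\{\eta\in\partial\Omega:\eta_t\in N\}$ decrease with $t$; let $m(t)$ be their $\sigma$-measure.

Let $t\geq s+4R$. Choose a maximal $2R$-separated family $(x_i)$ among the points of $\widehat K_s$ with height in $[t-2R,t+1+2R]$, and let $y_i$ be given by Lemma~\ref{lem:holes}. The balls $B_\Omega(y_i,4R)\supset B_\Omega(x_i,3R)$ cover $N\cap\{t\leq\tau\leq t+1\}$. The balls $B_\Omega(y_i,1/L)\subset B_\Omega(x_i,R)$ are pairwise disjoint, and are contained in
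\[\{x\in N:t-4R\leq\tau(x)\leq t+1+4R,\ \psi_Lx\notin N\}.\]
By Fact~\ref{fact:hilbert}.\ref{it:doubling}, there are constants $C,C'$, independent of $s$ and $t$, such that
\[m(t+1)\leq C\int_{t-4R}^{t+1+4R}\big(m(u)-m(u+L)\big)\,\mathrm du\leq C'\big(m(t-4R)-m(t+1+4R+L)\big).\]
With $T=8R+L+1$, it follows that $m(u+T)\leq\frac{C'}{1+C'}\,m(u)$ for all $u\geq s$. Therefore $m(t)\leq C_se^{-\alpha t}$, where $\alpha>0$ does not depend on $s$.

Let $\rho>0$ be such that $\Omega$ contains the Euclidean ball of radius $2\rho$ about $o$. By convexity it contains the ball of radius $2\rho e^{-t}$ about $\xi_t$. If $\xi\in K_s$ and $\eta\in\partial\Omega$ satisfy $|\xi-\eta|\leq\rho e^{-t}$, then $d_\Omega(\xi_t,\eta_t)\leq\frac12\log3<R$, and so $\eta_t\in N$. The $r$-neighbourhood of $K_s$ in $\partial\Omega$ thus has measure $O(r^\alpha)$ as $r\to0$. Since $\partial\Omega$ is bi-Lipschitz equivalent to a round sphere, $K_s$ has upper box dimension at most $d-1-\alpha$. This proves the theorem.\qed

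\section{A hyperbolic polyhedron with two families of facets}\label{sec:polyhedron}

From now on $d\geq4$.

\subsection{An arithmetic arrangement of walls}

Set $\zeta=e^{\mathrm i\pi/5}$, $\varphi=2\cos(\pi/5)=(1+\sqrt5)/2$ and $\cO=\Z[\varphi]$, so that $\Z[\zeta]=\cO\oplus\cO\zeta$. Write $V=V_0\oplus U_1\oplus U_2$, where $V_0=\R^{d-3}$ and $U_1,U_2$ are copies of $\C$. Endow $V$ with the Lorentzian form $\langle\cdot,\cdot\rangle$ given by
\[-\varphi y_0^2+y_1^2+\dots+y_{d-4}^2+|w_1|^2+|w_2|^2.\]
The symbol $\perp$ refers to this form. We see $\HH^d$ as the future sheet of the unit hyperboloid, and $x_0\in\HH^d$ is the point on the $y_0$-axis. For $Y\subset\HH^d$ we write $\widehat Y=\R_{>0}Y$. We denote by $\iota$ the isometry exchanging $U_1$ and $U_2$.

On the $\cO$-module $\cL=\cO^{d-3}\oplus\Z[\zeta]\oplus\Z[\zeta]$, the form takes values in $\frac12\cO$ and its Galois conjugate is positive definite. The isometries of $\HH^d$ preserving $\cL$ therefore form a cocompact lattice \cite{BHC}. For an integer $q\geq5$, let $\Delta$ be the finite-index subgroup acting trivially on $\cL/q\cL$. It is torsion-free.

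For $i\in\{1,2\}$ and $k\in\{0,1,2,3\}$, let $u_{i,k}$ be the vector $\zeta^k$ of $U_i$. A \emph{root of label $(i,k)$} is a vector $u\in\cL$ with $\langle u,u\rangle=1$ and $u\equiv u_{i,k}$ modulo $q\cL$. The corresponding \emph{wall} is $u^\perp\cap\HH^d$. Its \emph{family} is $i$ and its \emph{sign} is $(-1)^k$. The group $\Delta$ permutes the roots and preserves labels. Define $D>0$ by $\cosh D=q^2/8-1$.

\begin{lemma}\label{lem:walls}
Let $u,u'$ be roots of labels $(i,k)$ and $(i',k')$ with $|\langle u,u'\rangle|<\cosh D$. Then $\langle u,u'\rangle=\langle u_{i,k},u_{i',k'}\rangle$. If the labels are equal, then $u=u'$. If $i=i'$ and $k\neq k'$, then there is a linear isometry from $U_i$ onto $\R u+\R u'$ sending $u_{i,k}$ to $u$, $u_{i,k'}$ to $u'$, and each $u_{i,l}$ to a root of label $(i,l)$.
\end{lemma}

\begin{proof}
The number $c=2\langle u,u'\rangle-2\langle u_{i,k},u_{i',k'}\rangle$ lies in $q\cO$, and its Galois conjugate has modulus at most $4$ by the Cauchy--Schwarz inequality. If $c\neq0$, then its norm has modulus at least $q^2$, so $|c|\geq q^2/4$, contrary to the assumption. Hence $c=0$.

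If the labels are equal, then $u-u'$ is isotropic, also for the conjugate form, and so it vanishes. If $i=i'$ and $k\neq k'$, the determinant of $(\zeta^k,\zeta^{k'})$ in the basis $(1,\zeta)$ is $\pm1$ or $\pm\varphi$, which is a unit. So each $\zeta^l$ is an $\cO$-linear combination of $\zeta^k$ and $\zeta^{k'}$. The same combination of $u$ and $u'$ is a root of label $(i,l)$.
\end{proof}

In particular each wall has a single root and a single label, and an open ball of radius $D/2$ meets at most one wall of each label. Walls of different families meeting such a ball are orthogonal. If two walls of the same family meet it, then they belong to a pencil of four walls arranged like the four lines $(\zeta^k)^\perp\subset\C$, and no other wall of this family meets the ball. These four lines cut $\C$ into sectors of angle $\pi/5$ or $2\pi/5$, and the two sides of each sector have opposite signs.

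Fix a sector $\Pi_*\subset\C$ of angle $2\pi/5$. Let $\cP\subset\HH^d$ be the closed chamber of the arrangement such that $\widehat\cP$ coincides with $V_0\times\Pi_*\times\Pi_*$ near $x_0$. We call an open ball $B\subset\HH^d$ \emph{admissible} if its centre $x$ lies in $\cP$ and every wall meeting $B$ contains $x$. Let then $N_i$ be the span of the roots of the walls of family $i$ through $x$, and let $N_0=(N_1\oplus N_2)^\perp$. The sum $V=N_0\oplus N_1\oplus N_2$ is orthogonal, and
\begin{equation}\label{eq:local}
\widehat B\cap\widehat\cP=\widehat B\cap(N_0\times\Pi_1\times\Pi_2).
\end{equation}
Here $\Pi_i\subset N_i$ is the point $\{0\}$, or a half-line carrying a sign, or a sector of angle $\pi/5$ or $2\pi/5$ whose sides carry opposite signs.

\subsection{The stabilisers of two ridges}

Let $\Gamma_0$ be the stabiliser of $\cP$ in $\Delta$, and let $H_i$ be the stabiliser in $\Gamma_0$ of the codimension-two face $\cP_i=\cP\cap U_i^\perp$. Since $\Delta$ is cocompact and the arrangement is locally finite, $\Gamma_0$ acts cocompactly on $\cP$ and $H_i$ acts cocompactly on $\cP_i$. The group $H_i$ permutes the four walls containing $\cP_i$ and preserves labels, so it acts trivially on $U_i$. It is thus a convex cocompact group of isometries of $\HH^d\cap U_i^\perp\simeq\HH^{d-2}$. As $H_2=\iota H_1\iota$, the two groups have the same critical exponent $\delta\leq d-3$.

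\begin{lemma}\label{lem:delta}
The exponent $\delta$ tends to $d-3$ as $q\to\infty$.
\end{lemma}

\begin{proof}
Set $n=d-2$ and $\ell=D/3$, and work in $\HH^n=\HH^d\cap U_1^\perp$. Let $x\in\cP_1$. In the ball of radius $D/2$ about $x$, the set $\cP_1$ is defined by at most two inequalities $\langle u,\cdot\rangle\geq0$ and $\langle u',\cdot\rangle\geq0$, where $u,u'\in U_1^\perp$ are unit vectors with $\langle u,u'\rangle\geq-\cos(\pi/5)$. The projections of $u$ and $u'$ to $x^\perp$ have norm at least $1$, and their scalar product is $\langle u,u'\rangle+\langle u,x\rangle\langle u',x\rangle\geq-\cos(\pi/5)$. So a proportion at least $1/10$ of the unit vectors $v\in x^\perp$ satisfy $\langle u,v\rangle\geq0$ and $\langle u',v\rangle\geq0$. For these, $\cosh(\ell)x+\sinh(\ell)v\in\cP_1$.

Let $\mathsf A$ be the operator of averaging over spheres of radius $\ell$ in $\HH^n$. We have shown that $\mathsf A\mathbf 1_{\cP_1}\geq\frac1{10}\mathbf 1_{\cP_1}$. Fix a ball $B\subset\cP_1$ within distance $1$ of $x_0$, and let $Y_k$ be the set of points of $\cP_1$ within distance $k\ell+1$ of $x_0$. With hyperbolic volumes and the operator norm on $L^2(\HH^n)$,
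\[10^{-k}\vol(B)\leq\int_B\mathsf A^k\mathbf 1_{Y_k}\leq\|\mathsf A\|^k\sqrt{\vol(B)\vol(Y_k)}.\]
The volume growth rate of $\cP_1$ is $\delta$, so $\delta\geq-\frac2\ell\log(10\|\mathsf A\|)$.

It remains to recall the classical bound on $\|\mathsf A\|$. Apply Schur's test to the positive eigenfunction $y^{(n-1)/2}$ on the upper half-space. It bounds $\|\mathsf A\|$ by the mean of $(\cosh\ell-\sinh\ell\cos\vartheta)^{-(n-1)/2}$ over the unit sphere, where $\vartheta$ is the polar angle. This mean is $O((1+\ell)e^{-(n-1)\ell/2})$, and $\ell\to\infty$ with $q$.
\end{proof}

We assume from now on that $q$ is large enough that $\delta>d-4$. Then no finite-index subgroup of $H_i$ fixes a point at infinity or preserves a proper totally geodesic subspace of $\HH^{d-2}$. Hence $H_i$ acts strongly irreducibly on $U_i^\perp$.

\section{A family of divisible convex sets}\label{sec:examples}

The goal of this section is the following statement.

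\begin{prop}\label{prop:examples}
For every $t_0<1$, there are $t\in(t_0,1)$ with $t>0$, a number $\lambda>1$, a real basis $(e,e')$ of $\C$, and a subgroup $\Gamma\subset\GL(V)$ preserving an open convex cone $\cC$, such that:
\begin{enumerate}
\item $\Omega=\PR(\cC)$ is a rank-one divisible convex set, on which $\Gamma$ acts freely, properly and cocompactly;
\item $\Gamma$ contains $\Gamma_0$ and the two elements $z_1,z_2$, where $z_i$ is the identity on $U_i^\perp$ and acts on $U_i$ by $e\mapsto\lambda e$ and $e'\mapsto\lambda^te'$.
\end{enumerate}
\end{prop}

We will glue sixteen copies of $\cP$, using local models which are products along the splitting \eqref{eq:local}.

\subsection{Folding maps}\label{sec:folding}

Let $\mu_0>1$ be the solution of $(1+\mu_0)^2\cos^2(2\pi/5)=4\mu_0$. Fix $\mu>\mu_0$ and set $\cI=\{0,1\}^2$. To each possible factor $\Pi\subset N$ in \eqref{eq:local} we associate an open convex cone $E\subset N$, a map $f:E\to\Pi$, and an affine manifold $S$ whose components are quotients of $E$ to which $f$ descends. Each point of $S$ above the interior of $\Pi$ receives an \emph{index} in $\cI$.

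{\bf If $\Pi=N=\{0\}$,} we take $E=\{0\}$ and $S=\cI$, each point being its own index.

{\bf If $\Pi$ is a half-line of sign $\pm$,} we take $E=N$, with $f(w)=w$ on $\Pi$ and $f(w)=-\mu^{\mp1}w$ on $-\Pi$. We set $S=E\times\{0,1\}$. For $w\neq0$, the point $(w,m)$ has index $(0,m)$ if $w\in\Pi$, and $(1,m)$ otherwise.

{\bf If $\Pi$ is a sector of angle $\theta$,} let $v_\pm$ be the unit vector on the side of sign $\pm$. Let $s_\pm\in\GL(N)$ fix $v_\pm$ and act on its orthogonal by $-\mu^{\pm1}$. Set $z=s_+s_-^{-1}$. If $r$ is the orthogonal reflection exchanging $v_+$ and $v_-$, then $s_-^{-1}=rs_+r$, so $z=y^2$ with $y=s_+r$. We have
\[yv_-=v_+,\qquad yv_+=-\mu v_-+(1+\mu)\cos(\theta)\,v_+.\]
The characteristic polynomial of $y$ is thus $X^2-(1+\mu)\cos(\theta)X+\mu$. Since $\mu>\mu_0$ and $\theta\leq2\pi/5$, it has two distinct positive roots. They are both greater than $1$, because their product is $\mu>1$ and the polynomial is positive at $1$. We may therefore write the eigenvalues of $z$ as $\lambda$ and $\lambda^t$, with $\lambda>1$ and $0<t<1$. For $\theta=2\pi/5$ the discriminant vanishes at $\mu_0$, so
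\begin{equation}\label{eq:t}
t\to1\quad\text{as}\quad\mu\to\mu_0.
\end{equation}

Write $v_-=e+e'$, where $e$ and $e'$ are eigenvectors of $z$ for $\lambda$ and $\lambda^t$. The sector $y^k\Pi$ is spanned by $y^kv_-$ and $y^{k+1}v_-$. These sectors, which are the $z^k\Pi$ and the $z^ks_+\Pi$ for $k\in\Z$, therefore tile the quadrant $\{ae+be':a,b>0\}$. On this quadrant we define $f=z^{-k}$ on $z^k\Pi$ and $f=(z^ks_+)^{-1}$ on $z^ks_+\Pi$. The two neighbours of $\Pi$ are $s_+\Pi$ and $z^{-1}s_+\Pi=s_-\Pi$, and $f=s_\pm^{-1}$ on $s_\pm\Pi$. So $f$ is continuous and $z$-invariant. We extend it to the half-plane
\[E=\{ae+be':a>0\}\qquad\text{by}\qquad f(ae-be')=f(ae+be'),\quad f(ae)=0,\]
and we set $S=E/\langle z\rangle$. The index of $ae+be'$ is $(l,m)$, where $l=0$ if $ae+|b|e'$ lies in some $z^k\Pi$ and $l=1$ otherwise, while $m=0$ if $b>0$ and $m=1$ otherwise.

In all three cases, $f$ and the index identify a dense open subset of $S$ with $\interior_N(\Pi)\times\cI$. Moreover, the restriction of $f$ to a compact segment of $E$ is locally affine outside a countable closed set.

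\begin{lemma}\label{lem:folding}
The map $f$ is positively homogeneous and locally Lipschitz on $E$, the function $|f|^2$ is $\mathcal C^1$, and $|f|$ is convex. The induced map $S\to\Pi$ is proper.
\end{lemma}

\begin{proof}
This is clear for a point or a half-line, so consider a sector. Near a ray separating two tiles, $f$ is, up to powers of $z$ and the symmetry $b\mapsto-b$, the orthogonal product of the identity of a line with the folding map of a half-line. So $|f|^2$ is $\mathcal C^1$ there. When a point of the quadrant tends to a point $ae\in E$, it lies in $z^k(\Pi\cup s_+\Pi)$ with $k\to+\infty$, and there $f$ is given by linear maps of norm $O(\lambda^{-tk})$. Hence $f$ is locally Lipschitz, and $|f|^2$ is $\mathcal C^1$ on all of $E$.

Along any segment, the second derivative of $|f|^2$ is non-negative outside a countable set, so $|f|^2$ is convex. The function $|f|$ is then homogeneous with convex sublevel sets, hence convex.

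Finally, $|f(ae+be')|\asymp(|b|a^{-t})^{1/(1-t)}$. Indeed, both sides are positive, continuous, homogeneous and $z$-invariant on the quadrant, whose quotient by $\R_{>0}\times\langle z\rangle$ is compact. So $f$ is proper on the strip $1\leq a\leq\lambda$, which surjects onto $S$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:examples}}

We take $\lambda,t,e,e'$ to be those of the sector $\Pi_*$, with $\mu$ so close to $\mu_0$ that $t>t_0$; see \eqref{eq:t}.

{\bf First step:} We glue the local models.

For an admissible ball $B$, let $E_i$ and $S_i$ be associated to the factor $\Pi_i$ of \eqref{eq:local}, and set
\[X_B=\{(v,w_1,w_2)\in N_0\times S_1\times S_2:F(v,w_1,w_2)\in\widehat B\},\qquad F(v,w_1,w_2)=v+f(w_1)+f(w_2).\]
This is an affine manifold with linear changes of charts, and $F:X_B\to\widehat B\cap\widehat\cP$ is proper. The map $F$ and the two indices identify a dense open subset of $X_B$ with $(\widehat B\cap\interior\widehat\cP)\times\cI^2$.

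Let $B'\subset B$ be another admissible ball, with centre $x'$. We claim that these identifications extend to an isomorphism, linear in the charts, from $X_{B'}$ onto $F^{-1}(\widehat B')\subset X_B$. This is checked one factor at a time.
\begin{itemize}
\item If the component of $x'$ in $\Pi_i$ is zero, the two models are the same.
\item If it is an interior point of $\Pi_i$, we use that $S_i$ is $\interior(\Pi_i)\times\cI$ above the interior.
\item Otherwise it is a non-zero point on the side of sign $\pm$ of a sector. Above the union of the interior and of this open side, $S_i$ consists of two copies of $\interior(\Pi_i\cup s_\pm\Pi_i)$. On each of them $f$ is the product of the identity of the side with the folding map of a half-line of sign $\pm$, and the indices agree.
\end{itemize}

By density these extensions are unique, hence compatible. The $X_B$ therefore glue to an affine manifold $X$ with a proper map $F:X\to\widehat\cP$. It is Hausdorff, since any two points in a fibre of $F$ lie in a common $X_B$. The construction only involves the Lorentzian form, the families and the signs. So the actions of $\Gamma_0$ and $\R_{>0}$ on $\widehat\cP$ lift to $X$, preserving indices, and $\Gamma_0$ acts freely, properly and cocompactly on $X/\R_{>0}$. The manifold $X$ is connected, because for $B$ centred at $x_0$ the set $X_B$ is connected (see the next step) and meets all sixteen copies of $\interior\widehat\cP$.

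Let $\widetilde X$ be the universal cover and $\dev:\widetilde X\to V$ a developing map. It has linear holonomy and commutes with $\R_{>0}$. We still write $F$ for the induced map on $\widetilde X$. A \emph{segment} of $\widetilde X$ is a path $c:[0,1]\to\widetilde X$ such that $\dev\circ c$ is affine.

{\bf Second step:} If $B$ is admissible, then $\dev$ maps each component of $F^{-1}(\widehat B)\subset\widetilde X$ diffeomorphically onto an open convex set.

Each component of $X_B$ has as universal cover the set
\[W_B=\{(v,w_1,w_2)\in N_0\times E_1\times E_2:v+f(w_1)+f(w_2)\in\widehat B\}\subset V.\]
Indeed, write $v=sx+v'$, where $x$ is the centre of $B$ and $v'\perp x$. The defining condition reads $(|v'|^2+|f(w_1)|^2+|f(w_2)|^2)^{1/2}<\kappa s$ for some $\kappa>0$, so $W_B$ is convex by Lemma~\ref{lem:folding}. A component of $F^{-1}(\widehat B)$ in $\widetilde X$ is therefore covered by $W_B$. The composition of this covering with $\dev$ is the restriction of a linear isomorphism, which proves the claim.

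{\bf Third step:} We find a concave function on $\widetilde X$.

Set $\Phi=\sqrt{-\langle F,F\rangle}>0$ and $\overline F=F/\Phi$, which takes values in $\cP$. In the charts, $\Phi^2=-\langle v,v\rangle-|f(w_1)|^2-|f(w_2)|^2$. So $\Phi$ is $\mathcal C^1$ and $\overline F$ is locally Lipschitz. Along a segment, $F$ is locally affine outside a countable closed set. Differentiating $F=\Phi\overline F$ twice there, and pairing with $\overline F$, gives $\Phi''=-\Phi\,|\overline F{}'|^2$, where $|\overline F{}'|$ is the hyperbolic speed. Since $\Phi'$ is continuous, $\Phi$ is concave along the segment, and
\begin{equation}\label{eq:energy}
\int_0^1\Phi\,|\overline F{}'|^2\leq\Phi'(0)-\Phi'(1).
\end{equation}

{\bf Fourth step:} Any two points of $\widetilde X$ are joined by a segment.

This is a variation on an argument of Koszul \cite{Kos}. Fix $x\in\widetilde X$. The set of endpoints of segments issuing from $x$ is open, and we show that it is closed. Let $c_n$ be segments from $x$ with $c_n(1)\to y$. The paths $\dev\circ c_n$ converge to an affine path $l$. Their velocities are bounded and $\Phi$ is $\mathcal C^1$ near $x$ and $y$, so the right-hand side of \eqref{eq:energy} is bounded. By concavity, $\Phi$ is bounded away from $0$ along the $c_n$. The paths $\overline F\circ c_n$ thus have bounded energy, and after extraction they converge uniformly to a path in $\cP$.

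Choose $m\geq2$ such that, for $1\leq k\leq m-1$, this path sends $I_k=[\frac{k-1}m,\frac{k+1}m]$ into an admissible ball $B_k$. Assume that $c_n(\frac{k-1}m)$ converges, as is the case for $k=1$. The limit lies in a component $W$ of $F^{-1}(\widehat B_k)$, and $c_n(I_k)\subset W$ for large $n$. The set $\dev(W)$ is open and convex, it contains $l(\frac{k-1}m)$, and its closure contains $l(\frac{k+1}m)$. Hence it contains $l([\frac{k-1}m,\frac{k+1}m))$, and $c_n$ converges on this half-open interval to a lift of $l$. In particular $c_n(\frac km)$ converges, and we may continue by induction. For $k=m-1$, the point $y$ lies in $\overline W\cap F^{-1}(\widehat B_k)=W$. So $c_n$ converges to a segment from $x$ to $y$.

{\bf Fifth step:} We define $\cC$ and $\Gamma$.

By the previous step, $\dev$ identifies $\widetilde X$ with an open convex cone $\cC$. Suppose that $\cC$ contains a line. Then it contains a parallel line through a point above $\interior\widehat\cP$. On this line $\Phi$ is concave and positive, hence constant, and so $\overline F$ is constant by \eqref{eq:energy}. This is absurd, as $F$ is a local diffeomorphism above $\interior\widehat\cP$. Therefore $\Omega=\PR(\cC)$ is properly convex.

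Let $\Gamma$ be the group of all lifts to $\cC$ of elements of $\Gamma_0$. It acts linearly. It acts freely, properly and cocompactly on $\Omega$, which is the universal cover of $X/\R_{>0}$.

Take $B$ centred at $x_0$, and normalise $\dev$ so that it restricts to the inclusion $W_B\subset V$ on one component of $F^{-1}(\widehat B)$. Then $z_1$ and $z_2$ are deck transformations, so they lie in $\Gamma$. The copy of $\interior\widehat\cP$ whose indices are both $(0,0)$ has a lift on which $\dev=F$. Hence $\interior\widehat\cP\subset\cC$, and the lifts of elements of $\Gamma_0$ preserving this set show that $\Gamma_0\subset\Gamma$.

{\bf Sixth step:} The set $\Omega$ is rank-one.

Let $\xi_i$ be the attracting fixed point of a non-trivial element of $H_i$. It is an ideal point of $\cP_i$. This element is a proximal automorphism of $\Omega$, so $\xi_i$ is an extremal point of $\Omega$ (see \cite[\S2]{Zimmer}). By strong irreducibility of $H_i$ on $U_i^\perp$, we may assume that $\xi_1$ lies in none of the hyperplanes $u_{2,k}^\perp$, and $\xi_2$ in none of the $u_{1,k}^\perp$.

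The geodesic of $\HH^d$ from $\xi_1$ to $\xi_2$ lies in $\cP$. A wall of family $i$ containing it would be at distance zero from $\cP_i$, hence would be one of the $u_{i,k}^\perp$ by Lemma~\ref{lem:walls}, which we have excluded. So the geodesic meets $\interior\cP$, and the segment $[\xi_1,\xi_2]$ meets $\Omega$. By Section~\ref{sec:rank} the set $\Omega$ is irreducible, and it is rank-one by Fact~\ref{fact:zimmer}.\qed

\section{Three lemmas on products in the dividing group}\label{sec:products}

Fix data as in Proposition~\ref{prop:examples}. Implicit constants may depend on these data, but not on the integer $j$, which is always assumed to be large.

Let $(e_i,e_i')$ be the basis $(e,e')$ of $U_i$. Fix a Euclidean norm $\|\cdot\|$ on $V$ for which $e_1,e_1',e_2,e_2'$ are orthonormal and orthogonal to $V_0$. Singular values $\sigma_1\geq\sigma_2\geq\cdots$ refer to this norm. Let $a_i$ be the coordinate along $e_i$, and let $\pp=e_1\otimes a_1+e_2\otimes a_2$. The element $g=z_1z_2$ satisfies
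\begin{equation}\label{eq:g}
\lambda^{-n}g^n=\pp+O(\lambda^{-(1-t)n}).
\end{equation}

For $h\in H_1\smallsetminus\{1\}$, let $T_h=d_{\HH^d}(x_0,hx_0)$, so that $\|h\|\asymp e^{T_h}$. Let $\xi_h\in U_1^\perp$ be the isotropic vector representing the endpoint of the ray from $x_0$ through $hx_0$, normalised by $\langle\xi_h,x_0\rangle=-1$. Set $\eta_h=\xi_{h^{-1}}$. The Cartan decomposition gives
\begin{equation}\label{eq:cartan}
hv=-\tfrac12e^{T_h}\langle\eta_h,v\rangle\,\xi_h+O(\|v\|)\qquad\text{for all }v\in V.
\end{equation}

\subsection{Choice of the letters}

\begin{lemma}\label{lem:letters}
There are sets $\cH_j\subset H_1$ with $\#\cH_j\gtrsim j^{-d-2}\lambda^{\delta j}$, and real numbers $c_j$ with $|c_j|\asymp1$, such that for all distinct $h,h'\in\cH_j$,
\[\|h\|\asymp\lambda^j,\qquad|\lambda^{-j}a_2(he_2)-c_j|\leq j^{-2},\qquad\|\xi_h-\xi_{h'}\|\geq j\lambda^{-j}.\]
\end{lemma}

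\begin{proof}
Since $H_1$ is convex cocompact and non-elementary, $\#\{h\in H_1:T_h\leq T\}\asymp e^{\delta T}$ by a theorem of Sullivan \cite{Sul79}. So there are $\gtrsim\lambda^{\delta j}$ elements with $\|h\|\asymp\lambda^j$.

By irreducibility, there is a finite set $\mathcal F\subset H_1$ such that the vectors $ke_2$, for $k\in\mathcal F$, span $U_1^\perp$, and the forms $a_2\circ k$ span its dual. Then $\max_{k,k'\in\mathcal F}|a_2(khk'e_2)|\asymp\|h\|$ for all $h\in H_1$. Replacing each $h$ by a suitable $khk'$, we get $\gtrsim\lambda^{\delta j}$ elements with $\|h\|\asymp|a_2(he_2)|\asymp\lambda^j$. By the pigeonhole principle, a proportion $\gtrsim j^{-2}$ of them satisfy the second estimate with a common $c_j$.

If two of these elements satisfy $\|\xi_h-\xi_{h'}\|\leq\lambda^{-j}$, then $hx_0$ and $h'x_0$ are a bounded distance apart. By discreteness, a ball of radius $j\lambda^{-j}$ thus contains $\xi_h$ for at most $O(j^d)$ of them. We take for $\cH_j$ a maximal subset satisfying the third estimate.
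\end{proof}

Set $n_j=\lceil\sqrt j\,\rceil$. For $h\in\cH_j$, consider the two elements of $\Gamma$
\[\beta_1(h)=g^{n_j}z_1^jh\,g^{n_j},\qquad\beta_2(h)=\iota\beta_1(h)\iota=g^{n_j}z_2^j(\iota h\iota)\,g^{n_j}.\]
A \emph{block of level $j$} is a product $b=\beta_1(h)\beta_2(h')$ with $h,h'\in\cH_j$. Its \emph{normalisation} is $\overline b=c_j^{-1}\lambda^{-2j-4n_j}b$.

\subsection{Blocks are close to a projection of rank two}

\begin{lemma}\label{lem:blocks}
Every block $b$ of level $j$ satisfies $\overline b=\pp+O(j^{-2})$ and $\|\Lambda^3\overline b\|=O(\lambda^{-j})$.
\end{lemma}

\begin{proof}
The operator $\lambda^{-j}z_1^jh$ acts by $\lambda^{-j}z_1^j$ on $U_1$ and by $\lambda^{-j}h$ on $U_1^\perp$, so it is bounded. By \eqref{eq:g} and Lemma~\ref{lem:letters},
\[\lambda^{-j-2n_j}\beta_1(h)=\pp\,(\lambda^{-j}z_1^jh)\,\pp+O(j^{-2})=e_1\otimes a_1+c_j\,e_2\otimes a_2+O(j^{-2}).\]
The same holds for $\beta_2(h')$ with the indices $1$ and $2$ exchanged. Multiplying gives the first estimate.

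By \eqref{eq:cartan}, we have $\lambda^{-j}z_1^jh=A_h+O(\lambda^{-j})$, where $A_h$ is bounded, preserves $U_1$, and has rank one on $U_1^\perp$. The image of $\iota A_{h'}\iota$ is the sum of $U_2$ and a line. Since $g$ preserves $U_2\subset U_1^\perp$, the operator $A_hg^{2n_j}\iota A_{h'}\iota$ has rank at most two. So $\overline b$ is bounded and lies within $O(\lambda^{-j})$ of an operator of rank at most two. This gives the second estimate.
\end{proof}

\subsection{Ping-pong for the dual action}

For $\gamma\in\GL(V)$, let $\gamma^\vee$ be the inverse of its adjoint for the Lorentzian form. The map $\gamma\mapsto\gamma^\vee$ is a group automorphism, and $\|\gamma^\vee\|\asymp\|\gamma^{-1}\|$.

\begin{lemma}\label{lem:pingpong}
There is a non-empty set $\cU\subset\PR(V)$ such that, for $i\in\{1,2\}$ and all large $j$, the sets $\beta_i(h)^\vee\cU$ with $h\in\cH_j$ are pairwise disjoint subsets of $\cU$. Moreover $\|\beta_i(h)^\vee v\|\gtrsim\lambda^j\|v\|$ whenever $[v]\in\cU$.
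\end{lemma}

\begin{proof}
We take for $\cU$ a small $\iota$-invariant neighbourhood of the closure of $\HH^d$ in $\PR(V)$. By symmetry it suffices to treat $i=1$. We have $h^\vee=h$. The map $z_i^\vee$ is the identity on $U_i^\perp$, and its positive powers tend to zero on $U_i$. So $G_j=(g^\vee)^{n_j}$ converges to the projection $\pp_0$ onto $V_0$ along $U_1\oplus U_2$, and
\[\beta_1(h)^\vee=G_j\,(z_1^\vee)^jh\,G_j.\]

Since $|a_2(he_2)|\asymp\lambda^j$, formula \eqref{eq:cartan} gives $|\langle\eta_h,e_2\rangle|\gtrsim1$. The vector $\eta_h$ is isotropic, so $\pp_0\eta_h$ stays in a compact set of timelike vectors. Hence $|\langle\eta_h,\pp_0v\rangle|=|\langle\pp_0\eta_h,v\rangle|\gtrsim\|v\|$ for all $v$ with $\langle v,v\rangle\leq0$. If $\cU$ is small and $j$ is large, it follows that $|\langle\eta_h,G_jv\rangle|\gtrsim\|v\|$ for all $[v]\in\cU$. For such $v$, \eqref{eq:cartan} gives
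\[(z_1^\vee)^jh\,G_jv=s\,\big(\xi_h+O(\lambda^{-j})\big)\qquad\text{with }|s|\asymp\lambda^j\|v\|.\]
By the last estimate of Lemma~\ref{lem:letters}, the sets $(z_1^\vee)^jhG_j\,\cU$ are pairwise disjoint for large $j$, and so are their images under $G_j$. Finally, $\beta_1(h)^\vee v=s(\pp_0\xi_h+o(1))$, where $\pp_0\xi_h$ is timelike or isotropic and has norm $\asymp1$. This gives the inclusion in $\cU$ and the lower bound.
\end{proof}

\section{Proof of Theorem~\ref{thm:sharp}}\label{sec:sharp}

We show that the convex sets of Proposition~\ref{prop:examples} satisfy
\begin{equation}\label{eq:main}
\dimH\cN_\Omega\geq d-1-2(d-3-\delta)-2(1-t).
\end{equation}
The theorem follows, by choosing first $q$ large (Lemma~\ref{lem:delta}) and then $t$ close to $1$. Distances and volumes in $\PR(V)$ now refer to the round metric defined by $\|\cdot\|$.

Choose a unit vector $v_0\in\cC\smallsetminus\ker\pp$, and let $B_s\subset V$ be the open ball of radius $s$ about $v_0$. Fix $\rho\in(0,1/3)$ such that $\overline{B_{3\rho}}\subset\cC\smallsetminus\ker\pp$ and the $\Gamma$-translates of $\PR(B_{3\rho})$ are pairwise disjoint. Then fix $\kappa>0$, very small compared with $\rho$ and with the minimum of $\|\pp v\|$ on $\overline{B_{3\rho}}$. Every operator $T$ with $\|T-\pp\|\leq\kappa$ satisfies $1/2\leq\sigma_2(T)\leq\sigma_1(T)\leq2$, and $\|Tv\|\asymp1$ on $B_{3\rho}$.

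{\bf First step:} We estimate finite words.

Since $\pp^2=\pp$ and $\|\pp\|=1$, we have $\|\prod_j(\pp+R_j)-\pp\|\leq\prod_j(1+\|R_j\|)-1$ for any operators $R_j$. By Lemma~\ref{lem:blocks}, we can fix $j_0$ such that the lemmas of Section~\ref{sec:products} apply for $j\geq j_0$, and such that any product of normalised blocks of distinct levels $\geq j_0$ lies within $\kappa$ of $\pp$.

A \emph{word of generation $J$} is a product $\gamma=b_{j_0}\cdots b_J$, where $b_j$ is a block of level $j$. We set $\overline\gamma=\overline b_{j_0}\cdots\overline b_J$ and $M=M_J=\lambda^{j_0+\dots+J}$. As $\log M\asymp J^2$, any factor $e^{O(J^{3/2})}$ is $M^{o(1)}$ when $J\to\infty$. By Lemma~\ref{lem:pingpong}, different choices of letters give different elements of $\Gamma$. So there are at least $M^{2\delta+o(1)}$ words of generation $J$. Each of them satisfies
\begin{equation}\label{eq:words}
\|\gamma\|=M^{2+o(1)},\qquad\|\gamma^{-1}\|\geq M^{2+o(1)},\qquad|\det\gamma|=M^{2(1+t)+o(1)}.
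\end{equation}
These estimates follow respectively from $\|\overline\gamma\|\asymp1$, from Lemma~\ref{lem:pingpong}, and from $\det z_i=\lambda^{1+t}$. Furthermore $\sigma_3(\overline\gamma)\leq4\|\Lambda^3\overline\gamma\|$, so Lemma~\ref{lem:blocks} gives a constant $C_1$ such that
\begin{equation}\label{eq:sigma3}
\sigma_3(\overline\gamma)\leq r_J:=C_1^JM_J^{-1}=M_J^{-1+o(1)}.
\end{equation}

{\bf Second step:} We construct a measure on $\cN_\Omega$.

Let $\omega=(b_j)_{j\geq j_0}$ be an infinite sequence of blocks, with $b_j$ of level $j$, and let $\gamma_J$ be its initial word of generation $J$. We have
\[\overline\gamma_{J+1}-\overline\gamma_J=\overline\gamma_{J-1}(\overline b_J\overline b_{J+1}-\overline b_J)=O(J^{-2}),\]
so $\overline\gamma_J$ converges, uniformly in $\omega$, to an operator $T_\omega$. This operator lies within $\kappa$ of $\pp$, and it has rank exactly two by \eqref{eq:sigma3}. For $v\in B_{3\rho}$, the point $[T_\omega v]=\lim_J\gamma_J[v]$ lies in $\partial\Omega$, because $\Gamma$ acts properly. Hence $\PR(T_\omega B_{3\rho})$ is a non-trivial open segment of $\partial\Omega$, and it is contained in $\cN_\Omega$.

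Let $\nu$ be the law of $[T_\omega v]$, where the blocks $b_j$ and the vector $v\in B_\rho$ are chosen independently and uniformly. It is a probability measure carried by $\cN_\Omega$.

Fix $x\in\PR(V)$ and a large $J$, and write $r=r_J$. Call a word $\gamma$ of generation $J$ \emph{close} if $[T_\omega v]\in B(x,r)$ for some $v\in B_\rho$ and some $\omega$ starting with $\gamma$. Let $Z$ be the number of close words. For fixed $\omega$, the probability that $[T_\omega v]\in B(x,r)$ is $O(r)$, since both non-zero singular values of $T_\omega$ lie in $[1/2,2]$. Therefore
\begin{equation}\label{eq:nu}
\nu(B(x,r))\leq r\,Z\,M^{-2\delta+o(1)}.
\end{equation}

{\bf Third step:} Each close word $\gamma$ sends a subset of $\PR(B_{3\rho})$ of volume $\gtrsim r$ into $B(x,O(r))$.

Take $\omega$ and $v$ as in the definition. We have $T_\omega=\overline\gamma T'$ with $\|T'-\pp\|\leq\kappa$. Let $W'$ be the span of the first two right singular vectors of $\overline\gamma$, and $W''$ the span of the others. Write $T'v-v=w'+w''$ with $w'\in W'$ and $w''\in W''$. Since $\pp(\pp v-v)=0$, we have
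\[\|w'\|\leq2\|\overline\gamma(T'v-v)\|\leq20\kappa\leq\rho.\]
So $v'=v+w'$ lies in $B_{2\rho}$. By \eqref{eq:sigma3}, it satisfies $\overline\gamma v'=T_\omega v-\overline\gamma w''=T_\omega v+O(r)$.

Consider the vectors $v'+w+w_1$, where $w\in W''$ has norm at most $\rho/2$ and $w_1\in V$ has norm at most $r$. They lie in $B_{3\rho}$, and $\overline\gamma$ sends them to $T_\omega v+O(r)$. The vector $v'$ is at distance $\gtrsim1$ from $W''$, because $\|\overline\gamma v'\|\asymp1$. So their image in $\PR(V)$ contains a neighbourhood of thickness $\asymp r$ of a disc of radius $\asymp1$ in the hyperplane $\PR(\R v'+W'')$. This image has volume $\gtrsim r$, as claimed.

{\bf Fourth step:} We count the close words.

The Jacobian of $\gamma$ on $\PR(V)$ is everywhere at least $|\det\gamma|/\|\gamma\|^{d+1}$, which is $M^{2t-2d+o(1)}$ by \eqref{eq:words}. By the third step, the pairwise disjoint sets $\gamma\PR(B_{3\rho})$, for $\gamma$ close, each meet $B(x,O(r))$ in a set of volume at least $rM^{2t-2d+o(1)}$.

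These sets lie very near $\partial\Omega$. To see this, fix a basis of $V^*$ consisting of forms which are positive on $\cC$. One of them, say $\ell$, satisfies $\|\ell\circ\gamma^{-1}\|\gtrsim\|\gamma^{-1}\|$. The hyperplane $\PR(\ker(\ell\circ\gamma^{-1}))$ does not meet $\Omega$. For $v\in B_{3\rho}$, its distance to $[\gamma v]$ is
\[\asymp\frac{\ell(v)}{\|\ell\circ\gamma^{-1}\|\,\|\gamma v\|}\lesssim\frac1{\|\gamma^{-1}\|\,\|\gamma\|}\leq M^{-4+o(1)}.\]
Since $\partial\Omega$ is a Lipschitz hypersurface, the points of $B(x,O(r))$ within this distance of $\partial\Omega$ form a set of volume at most $r^{d-1}M^{-4+o(1)}$. Comparing volumes, we get
\[Z\leq r^{d-2}M^{2(d-2-t)+o(1)}.\]

Combining this with \eqref{eq:nu} and \eqref{eq:sigma3}, we obtain, uniformly in $x$,
\[\nu(B(x,r_J))\leq r_J^{\,d-1-2(d-2-t-\delta)+o(1)}.\]
Since $r_J\to0$ and $\log r_{J+1}/\log r_J\to1$, the same bound holds for all radii tending to zero. The mass distribution principle now gives \eqref{eq:main}.\qed

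\end{document}
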